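\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bfC{{\mathbf C}}
\def\calB{{\mathcal B}} \def\calD{{\mathcal D}} \def\calE{{\mathcal E}}
\def\calT{{\mathcal T}} \def\calU{{\mathcal U}} \def\calV{{\mathcal V}}
\def\dbC{{\mathbb C}} \def\dbF{{\mathbb F}} \def\dbQ{{\mathbb Q}}
\def\dbR{{\mathbb R}} \def\dbZ{{\mathbb Z}} \def\dbT{{\mathbb T}}
\def\grB{{\mathfrak B}} \def\grJ{{\mathfrak J}} \def\grM{{\mathfrak M}}
\def\grS{{\mathfrak S}}
\def\eps{\varepsilon}
\def\le{\leqslant} \def\ge{\geqslant}
\def\d{{\,{\rm d}}}

\begin{document}
\title[Simultaneous cubic equations]{Simultaneous cubic equations and rational repulsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hardy--Littlewood asymptotic formula is established for every non-singular system of $R$ cubic forms in at least $\lfloor 59R/3\rfloor$ variables, where Rydin Myerson's theorem requires $25R$. The proof rests on an estimate for cubic exponential sums to factorable squarefree moduli that is uniform in a real quadratic twist, and is stronger than that supplied by Weyl differencing.
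\end{abstract}
\maketitle

\section{Introduction}
If the relevant exponential sums exhibited square-root cancellation on the minor arcs, then the circle method would count the integral zeros of a non-singular system of $R$ cubic forms as soon as the number of variables exceeded $6R$. Kim and Yeon \cite{KY} have recently reached the corresponding barrier for quadratic forms. For general cubic systems it is still distant, and the estimates available for large $R$ have depended on Weyl differencing. In this paper we reduce the number of variables required by comparing values of the generating function at points which differ by a carefully chosen rational vector.

Let $\bfC=(C_1,\ldots ,C_R)$ be a system of cubic forms in $n$ variables with integral coefficients. We call $\bfC$ \emph{non-singular} when its Jacobian matrix has rank $R$ at every non-zero complex solution of $\bfC(x)=0$. By a box we mean a product of bounded intervals. Fix a box $\grB\subseteq [-1,1]^n$ of positive volume with sides of length at most $1$, and for $m\in \dbZ^R$ put
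$$N(P;m)=\#\{x\in \dbZ^n\cap P\grB:\bfC(x)=m\}.$$

\begin{theorem}\label{t1}
Suppose that $\bfC$ is non-singular and that $n\ge \lfloor 59R/3\rfloor$. Then there is a number $\delta>0$ such that
$$N(P;0)=\grS \grJ P^{n-3R}+O(P^{n-3R-\delta}),$$
where $\grS$ and $\grJ$ are the usual singular series and singular integral. One has $\grS\grJ>0$ whenever $\bfC$ has a non-trivial zero in every field $\dbQ_p$, and a non-trivial real zero in the interior of $\grB$. In particular, the projective variety $\bfC=0$ satisfies the Hasse principle.
\end{theorem}

Birch \cite{Bir} obtained this conclusion in 1962 for $n\ge 8R^2+9R$. The first condition linear in $R$ is due to Rydin Myerson \cite{RM19}, who showed that $n\ge 25R$ suffices, and this is the best general bound known to us. Theorem \ref{t1} improves on both results for every $R\ge 2$. For three forms, for example, we need $59$ variables in place of $75$. For two forms we need $39$, which is the number reached by Northey and Vishe \cite{NV} by means of a Kloosterman refinement. Special methods do much better for a single form (see Heath-Brown \cite{HB83} and Hooley \cite{Hoo}) and for diagonal systems (see Br\"udern and Wooley \cite{BW}).

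Theorem \ref{t1} is a case of a result which permits singularities. Write
$$\sigma=\max_{\beta\in \dbC^R\setminus\{0\}}\dim\{x\in \dbC^n:\nabla(\beta\cdot \bfC)(x)=0\}.$$
The quantities $\grS(m)$ and $\grJ(\mu)$ in the next theorem are defined in (\ref{7.3}).

\begin{theorem}\label{t2}
Suppose that $n-\sigma>56R/3$. Then there is a number $\delta>0$ such that, uniformly for $m\in \dbZ^R$, one has
$$N(P;m)=\grS(m)\grJ(P^{-3}m)P^{n-3R}+O(P^{n-3R-\delta}).$$
The singular series and singular integral converge absolutely.
\end{theorem}

Behind this formula lies a bound for the measure of the set on which
\begin{equation}\label{1.1}
S(\alpha)=\sum_{x\in \dbZ^n\cap P\grB}e(\alpha\cdot \bfC(x))
\end{equation}
is large. Here $e(z)=e^{2\pi iz}$, and $\alpha$ ranges over $\dbT^R$, where $\dbT=\dbR/\dbZ$. That bound may also be expressed as an estimate for fractional moments.

\begin{theorem}\label{t3}
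Suppose that $\sigma<n$ and $s\ge 56R/(3(n-\sigma))$. Then for each $\eps>0$ one has
$$\int_{\dbT^R}|S(\alpha)|^s\d\alpha\ll P^{sn-3R+\eps}.$$
\end{theorem}

We use the repulsion principle of Rydin Myerson \cite{RM18,RM19}. He observes that $S(\alpha+\beta)\overline{S(\alpha)}$ is a sum of exponential sums with cubic part $\beta\cdot \bfC$, in which $\alpha$ affects only the terms of lower degree. An estimate uniform in those terms therefore prevents $S(\alpha)$ and $S(\alpha+\beta)$ from being large together. In his work $\beta$ is a small real vector, and the estimate comes from Weyl differencing. This saves at most $P^{(n-\sigma)/4}$, and so gives no information about values of $|S(\alpha)|$ below $P^{n-(n-\sigma)/8}$. One is thereby led to a condition of the shape $n-\sigma>24R$. We take $\beta$ to be rational instead, and apply the following estimate.

\begin{theorem}\label{t4}
Let $\eps>0$, let $\eta>0$ be sufficiently small in terms of $n$ and $\eps$, and let $P$ be large. Suppose that $q\le P^3$ is squarefree, with all its prime factors in $(P^\eta,2P^\eta]$. Let $c$ be an integral cubic form in $n$ variables which is non-singular modulo each of these primes. Then for every real polynomial $\varphi$ of degree at most $2$, and every box $\calB\subseteq [-P,P]^n$, one has
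$$\sum_{x\in \dbZ^n\cap\calB}e\bigl(c(x)/q+\varphi(x)\bigr)\ll P^{n+\eps}\left(q^{-1/3}+(q/P^3)^{3/19}\right)^n.$$
The implicit constant depends at most on $n$, $\eps$ and $\eta$.
\end{theorem}

When $q$ is close to $P^{27/28}$, the saving here is $P^{9/28}$ in each variable, against the $P^{1/4}$ of Weyl differencing. The theorem may be compared with Sargos's sharpening \cite{Sar} of the third derivative test in one variable.

To prove Theorem \ref{t4}, we split $q$ into three factors of nearly equal size. Differencing by multiples of the first factor, as in the $q$-analogue of van der Corput's method \cite{HB78}, produces Gauss sums to the other two moduli. The resulting bound, obtained in \S4, involves the number of short vectors in a lattice of rank $2n$ determined by $\varphi$. Its proof uses some facts about finite fields from \S2, and a height function of the type introduced by Eskin, Margulis and Mozes \cite{EMM}, which we treat in \S3. If there are many short vectors then this bound is poor. However, each short vector gives a translation which changes the summand essentially only through its factor to the first modulus. In \S5 we average over these translations, and Deligne's theorem recovers most of the loss. Theorem \ref{t3} is deduced in \S6, and Theorems \ref{t1} and \ref{t2} in \S7.

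Throughout, $\eta$ is a small positive number, $P$ is sufficiently large in terms of $\eta$ and the other fixed data, and $w=P^\eta$. A natural number $q\le P^3$ is \emph{admissible} when it is squarefree and all its prime factors lie in $(w,2w]$. Such a number has at most $3/\eta$ prime factors. Implicit constants may depend on $n$, $\eps$ and $\eta$, and in \S\S6 and 7 also on $\bfC$ and $\grB$. We write $f\lesssim g$ when $f\ll w^Ag$ with an exponent $A$ depending at most on $n$ and $R$, and \emph{not} on $\eta$. Thus $\log P\lesssim 1$. We put $e_q(z)=e(z/q)$, and use $|x|$ for the Euclidean length of a vector. Sums over boxes are taken over their integral points.

\section{Some auxiliary estimates modulo primes}
In this section $p>3$ is prime, and $c$ is a cubic form over $\dbF_p$ which is non-singular, in the sense that $\nabla c$ has no non-trivial zero over $\overline{\dbF}_p$. Let $H(x)$ be the Hessian matrix of $c$. The trilinear form $z\cdot H(x)y$ is symmetric in $x$, $y$ and $z$, and
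\begin{equation}\label{2.1}
\nabla c(x+h)-\nabla c(x)=H(x+h/2)h.
\end{equation}
We write vectors with $2n$ coordinates as $v=(h,l)$, where $h$ and $l$ each have $n$ coordinates, and define the alternating form
$$\omega(v,v')=h\cdot l'-h'\cdot l.$$
A subgroup on which $\omega$ vanishes identically is called \emph{isotropic}. For each $z\in \dbF_p^n$, the subspace
$$L_z=\{(h,H(z)h):h\in \dbF_p^n\}$$
is isotropic. Our first lemma shows that a fixed isotropic subspace usually has small intersection with $L_z$.

\begin{lemma}\label{l21}
When $W$ is an isotropic subspace of $\dbF_p^{2n}$, one has
$$p^{-n}\sum_{z\in \dbF_p^n}\#(W\cap L_z)\le 2^n.$$
\end{lemma}

\begin{proof}
Let $U$ be the image of $W$ under the map $(h,l)\mapsto h$. If $(h,l)$ and $(h,l')$ both lie in $W$, then isotropy shows that $u\cdot (l-l')=0$ for all $u\in U$. The linear form $u\mapsto u\cdot l$ on $U$ therefore depends only on $h$, and we call it $\lambda_h$. An element of $W\cap L_z$ is determined by its first component $h$, which must satisfy
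$$z\cdot H(h)u=\lambda_h(u)\quad (u\in U).$$
For fixed $h$, this is a system of linear equations in $z$ of rank $\dim H(h)U$. The proportion of vectors $z$ satisfying it is consequently at most
$$p^{-\dim H(h)U}=(\#U)^{-1}\#\{u\in U:H(h)u=0\}.$$
We sum over $h\in U$, and substitute $x=u+h/2$ and $y=u-h/2$. By (\ref{2.1}), the average in the lemma is at most
$$(\#U)^{-1}\#\{(x,y)\in U^2:\nabla c(x)=\nabla c(y)\}.$$
For fixed $y$, these $n$ quadratic equations in $x$ have no common solution at infinity. They therefore have finitely many solutions over $\overline{\dbF}_p$, and at most $2^n$ by B\'ezout's theorem. The lemma follows.
\end{proof}

The subspaces $L_z$ arise from Gauss sums. In the next two lemmata, $a$, $b$ and $b'$ are non-zero elements of $\dbF_p$.

\begin{lemma}\label{l22}
For each $(h,l)\in \dbF_p^{2n}$, one has
$$\biggl|p^{-n}\sum_{x\in \dbF_p^n}e_p\bigl(a(c(x+bh)-c(x))+b'l\cdot x\bigr)\biggr|^2=p^{-n}\#\{z\in \dbF_p^n:(h,l)\in L_z\}.$$
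\end{lemma}

\begin{proof}
The argument $f(x)$ of the exponential has degree at most $2$, so that $f(x+u/2)-f(x-u/2)=u\cdot \nabla f(x)$. On expanding the square and summing over $u$, we find that the left hand side is the proportion of vectors $x$ with $\nabla f(x)=0$. By (\ref{2.1}), the latter equation says that $l=H(z)h$, where $z=-(ab/b')(x+bh/2)$. Since $z$ runs over $\dbF_p^n$ with $x$, the proof is complete.
\end{proof}

We also need an inequality of Bessel type. For $v=(h,l)$, put
$$F_v(x)=e_p\bigl(ac(x+bh)+b'l\cdot x\bigr).$$

\begin{lemma}\label{l23}
Let $W$ be an isotropic subspace of $\dbF_p^{2n}$ on which the map $(h,l)\mapsto h$ is injective, and let $v_0\in \dbF_p^{2n}$. Then for any complex numbers $\kappa_v$, one has
$$p^{-n}\sum_{x\in \dbF_p^n}\biggl|\sum_{v\in v_0+W}\kappa_vF_v(x)\biggr|^2\le 4^n\sum_{v\in v_0+W}|\kappa_v|^2.$$
The same holds when the $\kappa_v$ lie in a finite dimensional Hilbert space.
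\end{lemma}

\begin{proof}
With $v_0=(h_0,l_0)$, we have
$$F_{v_0+v}(x)=e_p(b'l_0\cdot x)e_p(-bb'l\cdot h_0)F_v(x+bh_0),$$
and so we may suppose that $v_0=0$. By hypothesis, $W$ is the graph of a linear map $B:U\to \dbF_p^n$ on a subspace $U$, with $h\cdot Bh'=h'\cdot Bh$ for $h,h'\in U$. On extending a basis of $U$ to one of $\dbF_p^n$, we see that $B$ extends to a symmetric $n\times n$ matrix. Put
$$\rho(x)=b'(2b)^{-1}x\cdot Bx\quad \text{and}\quad G(x)=e_p(ac(x)+\rho(x)).$$
Then for $v=(h,Bh)\in W$ one has $F_v(x)=e_p(-\rho(x)-\rho(bh))G(x+bh)$. Write $\kappa'_h=\kappa_ve_p(-\rho(bh))$. By Parseval's identity, the left hand side in the lemma equals
\begin{equation}\label{2.2}
\sum_{\xi\in \dbF_p^n}|\widehat G(\xi)|^2\biggl|\sum_{h\in U}\kappa'_he_p(b\xi\cdot h)\biggr|^2,
\end{equation}
where $\widehat G(\xi)=p^{-n}\sum_xG(x)e_p(-\xi\cdot x)$.

Deligne's theorem \cite[Th\'eor\`eme 8.4]{Del} gives $|\sum_xe_p(f(x))|\le 2^np^{n/2}$ for any cubic polynomial $f$ in $n$ variables over $\dbF_p$ whose cubic part is non-singular. Hence $|\widehat G(\xi)|^2\le 4^np^{-n}$, and a second application of Parseval's identity bounds (\ref{2.2}) as required. The final assertion follows on taking coordinates in an orthonormal basis.
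\end{proof}

\section{A mean value estimate for lattices}
Let $\|\cdot\|$ be a norm on $\dbR^{2n}$, induced by an inner product, with the property that
\begin{equation}\label{3.1}
|\omega(v,v')|\le \|v\|\,\|v'\|.
\end{equation}
The estimates of this section are uniform in this norm. For a lattice $\Lambda$ of rank $2n$, write
$$Z(\Lambda;r)=\#\{v\in \Lambda:\|v\|\le r\}.$$
For a subgroup $\Delta$ of $\Lambda$, let $\det\Delta$ be the covolume of $\Delta$ in its real span, with $\det\{0\}=1$. We call $\Delta$ \emph{primitive} when it is the intersection of $\Lambda$ with that span. If $\mu_1,\ldots ,\mu_{2n}$ are the successive minima of $\Lambda$, then the standard theory (see \cite[Chapter 12]{Dav}) gives
\begin{equation}\label{3.2}
Z(\Lambda;r)\asymp \prod_{i=1}^{2n}\max\{1,r/\mu_i\}\asymp \max_{\Delta\subseteq \Lambda}\frac{r^{\operatorname{rank}\Delta}}{\det\Delta}.
\end{equation}
In particular, one has $Z(\Lambda;tr)\ll t^{2n}Z(\Lambda;r)$ for $t\ge 1$.

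Now let $d$ be admissible, and let $c$ be an integral cubic form which is non-singular modulo each prime factor of $d$. For $z\in (\dbZ/d\dbZ)^n$, define
$$\Lambda(d,z)=\{(h,l)\in \dbZ^{2n}:l\equiv H(z)h\ ({\rm mod}\ d)\}.$$

\begin{lemma}\label{l31}
One has
$$d^{-n}\sum_{z\bmod d}Z(\Lambda(d,z);d^{1/2})\lesssim Z(\dbZ^{2n};d^{-1/2}).$$
\end{lemma}

\begin{proof}
We impose the congruences one prime at a time, keeping track of a weighted form of the last expression in (\ref{3.2}). This manner of weighting the ranks goes back to \cite{EMM}; see also \cite{EM} and \cite{BQ}. Put $\Theta=(2w)^n$, and when $\Delta$ has rank $j$, define
$$\psi(\Delta;r)=\Theta^{j^2}r^j/\det\Delta\quad \text{and}\quad \Psi(\Lambda;r)=\max_{\Delta\subseteq \Lambda}\psi(\Delta;r).$$
The maximum is attained at a primitive subgroup, and (\ref{3.2}) shows that
\begin{equation}\label{3.3}
Z(\Lambda;r)\ll \Psi(\Lambda;r)\lesssim Z(\Lambda;r).
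\end{equation}
Say that a primitive subgroup $\Delta$ is \emph{dominant} for $(\Lambda,r)$ when $\psi(\Delta;r)>\Theta^{-1}\Psi(\Lambda;r)$. We require two properties of such subgroups.

First, there are at most $2n+1$ of them. For suppose that $\Delta$ and $\Delta'$ are primitive, of ranks $j$ and $j'$, and that neither contains the other. The rank $i$ of $\Delta\cap\Delta'$ is then smaller than both $j$ and $j'$, whence
$$i^2+(j+j'-i)^2-j^2-j'^2=2(j-i)(j'-i)\ge 2.$$
Since $\det(\Delta\cap \Delta')\det(\Delta+\Delta')\le \det\Delta\det\Delta'$ (see \cite[Lemma 5.6]{EMM}), it follows that
$$\Theta^2\psi(\Delta;r)\psi(\Delta';r)\le \Psi(\Lambda;r)^2.$$
Thus $\Delta$ and $\Delta'$ cannot both be dominant. The dominant subgroups therefore form a chain, and have distinct ranks.

Secondly, a dominant subgroup is spanned by short vectors. Let $\Delta$ be dominant of rank $j\ge 1$, with successive minima $\nu_1\le \ldots \le \nu_j$, and let $\Delta^-$ be generated by independent vectors attaining the first $j-1$ of these. Minkowski's second theorem gives $\det\Delta\gg \nu_j\det\Delta^-$. Since $\psi(\Delta;r)>\Theta^{-1}\psi(\Delta^-;r)$, we deduce that
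\begin{equation}\label{3.4}
\nu_j\le A_0\Theta^{4n}r,
\end{equation}
where $A_0\ge 1$ depends only on $n$.

Write $d=p_1\cdots p_k$ and $d_s=p_1\cdots p_s$, and put
$$\Lambda_s=\Lambda(d_s,z)\quad \text{and}\quad r_s=(2A_0\Theta^{4n})^{-1}d^{-1/2}d_s\quad (0\le s\le k).$$
Fix $s<k$ and the class of $z$ modulo $d_s$. The form $\omega$ takes values in $d_s\dbZ$ on $\Lambda_s$. By (\ref{3.4}), a subgroup dominant for $(\Lambda_s,r_s)$ is spanned over $\dbQ$ by elements of norm at most $\frac12d^{-1/2}d_s$. By (\ref{3.1}), the value of $|\omega|$ on two of these is smaller than $d_s$. Every such subgroup is therefore isotropic.

Let $p=p_{s+1}$. The index of $\Lambda_s$ in $\dbZ^{2n}$ is prime to $p$, so a primitive subgroup $\Delta$ of $\Lambda_s$ of rank $j$ reduces modulo $p$ to a subspace $\overline\Delta$ of $\dbF_p^{2n}$ of dimension $j$. The index of $\Delta\cap \Lambda_{s+1}$ in $\Delta$ is $p^j/\#(\overline\Delta\cap L_z)$, and hence
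$$\psi(\Delta\cap\Lambda_{s+1};r_{s+1})=\#(\overline\Delta\cap L_z)\,\psi(\Delta;r_s).$$
Every primitive subgroup of $\Lambda_{s+1}$ has the shape $\Delta\cap \Lambda_{s+1}$. Moreover, if $\Delta$ is not dominant, then the right hand side is at most $\Psi(\Lambda_s;r_s)$, because $\#L_z\le \Theta$. Consequently,
$$\Psi(\Lambda_{s+1};r_{s+1})\le \Psi(\Lambda_s;r_s)\biggl(1+\sum_{\Delta\ \text{dominant}}\#(\overline\Delta\cap L_z)\biggr).$$
The dominant subgroups do not depend on the class of $z$ modulo $p$. By Lemma \ref{l21}, the average of the last factor over that class is at most $1+(2n+1)2^n$.

On iterating, and recalling that $k\le 3/\eta$, we obtain
$$d^{-n}\sum_{z\bmod d}\Psi(\Lambda(d,z);r_k)\ll \Psi(\dbZ^{2n};r_0).$$
Since $d^{1/2}\lesssim r_k$ and $r_0\le d^{-1/2}$, the lemma follows from (\ref{3.2}) and (\ref{3.3}).
\end{proof}

\section{Twisted cubic sums, I: differencing}
Let $q$, $c$ and $\varphi$ be as in Theorem \ref{t4}. Until the final paragraph of \S5, we suppose that $q$ has exactly $3k$ prime factors, with $k\ge 1$. Put $K=q^{1/3}$. Then $w^k\le K\le P$, and $w^k\asymp K$. Every divisor of $q$ with $k$ prime factors is also of order $K$.

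Write the quadratic part of $\varphi$ as $\frac12x\cdot Mx$, with $M$ real and symmetric. For $v=(h,l)\in \dbR^{2n}$, define
\begin{equation}\label{4.1}
E(v)=qMh-l\quad \text{and}\quad \|v\|^2=qP^{-2}|h|^2+q^{-1}P^2|E(v)|^2.
\end{equation}
The symmetry of $M$ gives $\omega(v,v')=h'\cdot E(v)-h\cdot E(v')$, and so this norm satisfies (\ref{3.1}). We measure the influence of $\varphi$ by means of the quantity
$$Z_0=Z(\dbZ^{2n};K^{-1/2}).$$

\begin{lemma}\label{l41}
Suppose that $q=q_1Q$, where $q_1$ has $k$ prime factors, and that $(a,Q)=1$. Let $\calD$ be a box with sides of length $O(P)$. Then, uniformly for $\xi\in \dbR^n$, one has
$$\sum_{r\bmod q_1}\biggl|\sum_{\substack{x\in \calD\\ x\equiv r\ ({\rm mod}\ q_1)}}e\bigl(ac(x)/Q+\varphi(x)+\xi\cdot x\bigr)\biggr|^2\lesssim P^nZ_0.$$
\end{lemma}

\begin{proof}
Expanding the square, we bound the left hand side by
$$\sum_{|h|\ll P/K}\biggl|\sum_{x\in \calD\cap(\calD-q_1h)}e_Q\bigl(a(c(x+q_1h)-c(x))\bigr)e(q_1Mh\cdot x)\biggr|.$$
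The first exponential here equals $\sum_{l\bmod Q}\Gamma(h,l)e_Q(-l\cdot x)$, where
$$\Gamma(h,l)=Q^{-n}\sum_{y\bmod Q}e_Q\bigl(a(c(y+q_1h)-c(y))+l\cdot y\bigr).$$
Note that $q_1Mh-l/Q=E(v)/Q$ for $v=(h,l)$. For each $h$, we choose the representatives $l$ so that the coordinates $E_i(v)$ of $E(v)$ lie in $(-Q/2,Q/2]$. Summing the geometric progressions in $x$, we obtain the upper bound
\begin{equation}\label{4.2}
\ll P^n\sum_v|\Gamma(v)|\prod_{i=1}^n\bigl(1+P|E_i(v)|/Q\bigr)^{-1},
\end{equation}
in which $v$ runs over the pairs $(h,l)$ just described.

Write $Q=q_2q_3$, where $q_2$ and $q_3$ each have $k$ prime factors, and put
$$\gamma_j(v)=q_j^{-n}\#\{z\bmod q_j:v\in \Lambda(q_j,z)\}\quad (j=2,3).$$
By the Chinese Remainder Theorem and Lemma \ref{l22}, one has $|\Gamma(v)|^2=\gamma_2(v)\gamma_3(v)$. Hence $|\Gamma(v)|\le \gamma_2(v)+\gamma_3(v)$.

We divide the range of $E(v)$ into the cubes $(Q/P)(t+[0,1)^n)$, with $t\in \dbZ^n$ and $|t|\ll P$. On such a cube the product in (\ref{4.2}) is $O(\prod_i(1+|t_i|)^{-1})$, and the sum of these weights over $t$ is $O((\log P)^n)$. By (\ref{4.1}), the set of vectors $v$ with $|h|\ll P/K$, and with $E(v)$ in a given cube, has diameter $O(K^{1/2})$ in the norm $\|\cdot\|$. It therefore contains $O(Z(\Lambda(q_j,z);q_j^{1/2}))$ points of $\Lambda(q_j,z)$. Thus the expression (\ref{4.2}) is
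$$\ll P^n(\log P)^n\sum_{j=2}^3q_j^{-n}\sum_{z\bmod q_j}Z(\Lambda(q_j,z);q_j^{1/2}).$$
Since $q_j\asymp K$, an application of Lemma \ref{l31} completes the proof.
\end{proof}

\section{Twisted cubic sums, II: short translations}
We retain the notation of \S4, and put $X=P/K^2$. In order to offset the factor $Z_0$ in Lemma \ref{l41}, we seek a large set of short vectors to which Lemma \ref{l23} can be applied. The injectivity hypothesis of that lemma may fail at some of the primes dividing $q$. A determinant argument limits the extent of this failure, and we reduce its effect further through the choice of $q_1$.

\begin{lemma}\label{l51}
There exist a divisor $q_1$ of $q$ with $k$ prime factors, and a finite non-empty set $\calV\subset \dbZ^{2n}$, with the following properties.
\begin{enumerate}
\item[(i)] One has $\|v\|\ll K^{-1/2}$ for each $v\in \calV$.
\item[(ii)] Whenever $(ab,q_1)=1$ and $\kappa_v\in \dbC$, one has
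$$\sum_{x\bmod q_1}\biggl|\sum_{v=(h,l)\in \calV}\kappa_ve_{q_1}\bigl(ac(x+bh)+l\cdot x\bigr)\biggr|^2\ll K^n\sum_{v\in \calV}|\kappa_v|^2.$$
\item[(iii)] One has $Z_0\lesssim (1+X^{1/10}+X/K)^n\,\#\calV$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v_i=(h_i,l_i)$ $(1\le i\le 2n)$ be linearly independent vectors attaining the successive minima of $\dbZ^{2n}$ in the norm (\ref{4.1}), and put $\ell_i=K^{-1/2}\|v_i\|^{-1}$. Then (\ref{3.2}) and (\ref{4.1}) give
\begin{equation}\label{5.1}
Z_0\asymp \prod_{i=1}^{2n}\max\{1,\ell_i\},\qquad |h_i|\le \frac{X}{\ell_i},\qquad |E(v_i)|\le \frac{1}{XK\ell_i}.
\end{equation}
For $1\le s\le k$, let $J_s=\{i:\ell_i\ge w^s\}$. If $J_1$ is empty, then $Z_0\lesssim 1$, and we may take $\calV=\{0\}$ with any choice of $q_1$. Suppose, then, that $J_1$ is non-empty.

For $i\in J_1$ we have $\|v_i\|<1$. By (\ref{3.1}), these vectors generate an isotropic subgroup, and in particular $\#J_1\le n$. Also, since $XK=P/K\ge 1$, we have $|E(v_i)|<1$ for $i\in J_1$. This forces $h_i\ne 0$, whence $\ell_i\le X$. We may therefore write
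$$X=K^y\quad \text{and}\quad \ell_i=K^{\lambda_i},\quad \text{with}\quad 0<\lambda_i\le y\quad (i\in J_1).$$
Put $\tau=\min\{3,1+2y\}$.

We begin with the choice of $q_1$. For $p\mid q$, let $d_s(p)$ be the amount by which the rank modulo $p$ of the vectors $h_i$ $(i\in J_s)$ falls short of $\#J_s$. Let $\overline d_s$ be the average of $d_s(p)$ over the $3k$ primes dividing $q$. We claim that
\begin{equation}\label{5.2}
K^{\tau\overline d_s}\ll \prod_{i\in J_s}K^{y-\lambda_i}.
\end{equation}
We may suppose that $j=\#J_s$ is positive. Let $j-d$ be the rank of the same vectors $h_i$ over $\dbQ$, so that $d\le d_s(p)$ for every $p$. The matrix with rows $(h_i,l_i)$ $(i\in J_s)$ has rank $j$. Choose $j-d$ of its first $n$ columns which span all of these $n$ columns, and adjoin $d$ of the remaining columns so as to obtain a non-zero minor $D$. Modulo $p$, the corresponding square matrix has rank at most $j-d_s(p)+d$, and thus $p^{d_s(p)-d}$ divides $D$.

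On the other hand, by subtracting real linear combinations of the first $j-d$ columns, we may replace the entries of $l_i$ in the last $d$ columns by those of $-E(v_i)$ without changing $D$. Then (\ref{5.1}) shows that
$$K^{3(\overline d_s-d)}\ll \prod_{p\mid q}p^{d_s(p)-d}\le |D|\ll X^{j-d}(XK)^{-d}\prod_{i\in J_s}\ell_i^{-1}=K^{-(1+2y)d}\prod_{i\in J_s}K^{y-\lambda_i}.$$
Since $3(\overline d_s-d)+(1+2y)d\ge \tau\overline d_s$, this confirms (\ref{5.2}).

By averaging over all ordered $k$-tuples of distinct primes dividing $q$, we find one such tuple $(p_1,\ldots ,p_k)$ for which
\begin{equation}\label{5.3}
\sum_{s=1}^kd_s(p_s)\le \sum_{s=1}^k\overline d_s.
\end{equation}
We take $q_1=p_1\cdots p_k$. For each $s$, choose $I_s\subseteq J_s$ with $\#I_s=\#J_s-d_s(p_s)$ so that the vectors $h_i$ $(i\in I_s)$ are linearly independent modulo $p_s$. Define
$$\calU_s=\Bigl\{\sum_{i\in I_s}t_iv_i:t_i\in \dbZ,\ 0\le t_i<p_s\Bigr\}$$
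and
$$\calV=\{u_1+p_1u_2+\ldots +p_1\cdots p_{k-1}u_k:u_s\in \calU_s\}.$$
Since the $v_i$ are independent, distinct tuples $(u_1,\ldots ,u_k)$ give distinct elements of $\calV$.

For $i\in J_1$, let $m_i$ be the largest index $s\le k$ with $i\in J_s$. Then
\begin{equation}\label{5.4}
w^{-1}K^{\min\{1,\lambda_i\}}\ll w^{m_i}\le K^{\min\{1,\lambda_i\}}.
\end{equation}
The coefficient of $v_i$ in an element of $\calV$ is smaller than $p_1\cdots p_{m_i}\le 2^k\ell_i$, and this proves (i).

We turn to (ii). By the Chinese Remainder Theorem, the function $e_{q_1}(ac(x+bh)+l\cdot x)$ of $x$ is a tensor product $F_v^{(1)}\otimes\cdots\otimes F_v^{(k)}$. Here $F_v^{(s)}$ is a function on $\dbF_{p_s}^n$ of the kind considered in Lemma \ref{l23}. It depends only on $v$ modulo $p_s$, and hence only on $u_1,\ldots ,u_s$. When $u_1,\ldots ,u_{s-1}$ are fixed and $u_s$ varies, the class of $v$ modulo $p_s$ runs once over a coset of the span of the vectors $v_i$ $(i\in I_s)$. This span satisfies both hypotheses of Lemma \ref{l23}. For $0\le s\le k$, put
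$$g_s(u_1,\ldots ,u_s)=\sum_{u_{s+1},\ldots ,u_k}\kappa_vF_v^{(s+1)}\otimes\cdots\otimes F_v^{(k)},$$
so that $g_k=\kappa_v$ and $g_{s-1}=\sum_{u_s}F_v^{(s)}\otimes g_s$. Writing $\|\cdot\|_2$ for the root mean square of a function, we find from the vector-valued form of Lemma \ref{l23} that
$$\|g_{s-1}(u_1,\ldots ,u_{s-1})\|_2^2\le 4^n\sum_{u_s\in \calU_s}\|g_s(u_1,\ldots ,u_s)\|_2^2.$$
It follows that $\|g_0\|_2^2\le 4^{nk}\sum_v|\kappa_v|^2$, which gives (ii).

It remains to prove (iii). Since $w\le K$, the bound (\ref{5.2}) implies that $w^{\overline d_s}\ll \prod_{i\in J_s}w^{(y-\lambda_i)/\tau}$. Hence, by (\ref{5.3}),
$$\#\calV=\prod_{s=1}^kp_s^{\#I_s}\ge \prod_{s=1}^kw^{\#J_s-\overline d_s}\gg \prod_{i\in J_1}w^{m_i}\cdot w^{-m_i(y-\lambda_i)/\tau}.$$
In view of (\ref{5.1}) and (\ref{5.4}), we therefore have $Z_0/\#\calV\lesssim \prod_{i\in J_1}K^{f(\lambda_i)}$, where
$$f(\lambda)=\max\{\lambda-1,0\}+\min\{1,\lambda\}(y-\lambda)/\tau\quad (0\le \lambda\le y).$$
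When $\lambda\ge 1$, one has $f(\lambda)\le y-1$. When $\lambda\le 1$ and $y\le 6/5$, one has $2\tau\ge 5y$, and so
$$f(\lambda)\le y^2/(4\tau)\le y/10.$$
Finally, when $\lambda\le 1$ and $y>6/5$, one has
$$f(\lambda)=\tfrac13\bigl(\lambda(y-1)+\lambda(1-\lambda)\bigr)\le \tfrac13\bigl(y-1+\tfrac14\bigr)\le y-1.$$
Thus $K^{f(\lambda_i)}\le X^{1/10}+X/K$ in every case. Since $\#J_1\le n$, we obtain (iii).
\end{proof}

We now combine the two lemmata.

\begin{proof}[The proof of Theorem \ref{t4}]
Write $g(x)=e(c(x)/q+\varphi(x))$ and $\calT=\sum_{x\in \calB}g(x)$. Take $q_1$ and $\calV$ from Lemma \ref{l51}, put $Q=q/q_1$, and choose integers with $a_1Q+a_2q_1=1$. Then
$$g(x)=e_{q_1}(a_1c(x))G(x),\quad \text{where}\quad G(x)=e\bigl(a_2c(x)/Q+\varphi(x)\bigr).$$
Let $v=(h,l)\in \calV$, and put $\theta_v=E(v)/q_1$. Since $QMh=l/q_1+\theta_v$, we have
\begin{equation}\label{5.5}
g(x+Qh)=\zeta_vG(x)\Phi_v(x)e(\theta_v\cdot x),
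\end{equation}
where $\zeta_v$ is unimodular and independent of $x$, and
$$\Phi_v(x)=e_{q_1}\bigl(a_1c(x+Qh)+l\cdot x\bigr).$$
By Lemma \ref{l51}(i) and (\ref{4.1}), one has $|Qh|\ll P$ and $|\theta_v|\ll P^{-1}$. In particular, all the boxes $\calB-Qh$ lie in a single box $\calD$ with sides of length $O(P)$.

For $x\in \dbZ^n$, Fourier inversion gives
$$1_\calB(x+Qh)e(\theta_v\cdot x)=\int_{[-1/2,1/2]^n}\kappa_v(\xi)e(\xi\cdot x)\d\xi,$$
where $\kappa_v(\xi)=\sum_{u\in \calB-Qh}e((\theta_v-\xi)\cdot u)$. The bound for $\theta_v$ ensures that, uniformly in $v$, one has
$$\kappa_v(\xi)\ll \kappa^*(\xi),\quad \text{where}\quad \kappa^*(\xi)=\prod_{i=1}^n\min\{P,|\xi_i|^{-1}\}.$$
We translate the variable in $\calT$ by $Qh$, apply (\ref{5.5}), and sum over $v$. This yields
$$\calT\,\#\calV=\int_{[-1/2,1/2]^n}\sum_{x\in \calD}G(x)e(\xi\cdot x)\sum_{v\in \calV}\zeta_v\kappa_v(\xi)\Phi_v(x)\d\xi.$$
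The sum over $v$ depends only on the class of $x$ modulo $q_1$. We apply Cauchy's inequality to the sum over these classes. By Lemmata \ref{l41} and \ref{l51}(ii), the integrand is
$$\lesssim (P^nZ_0)^{1/2}(K^n\#\calV)^{1/2}\kappa^*(\xi).$$
The integral of $\kappa^*$ is $O((\log P)^n)$, and so Lemma \ref{l51}(iii) shows that
$$|\calT|^2\lesssim (PK)^nZ_0/\#\calV\lesssim P^{2n}\left(KP^{-1}+K^{4/5}P^{-9/10}+K^{-2}\right)^n.$$
Now $K\le P$, and
$$K^{4/5}P^{-9/10}=(K^{-2})^{1/20}\left((K/P)^{18/19}\right)^{19/20}.$$
Since $K=q^{1/3}$, we conclude that
\begin{equation}\label{5.6}
\calT\lesssim P^n\left(q^{-1/3}+(q/P^3)^{3/19}\right)^n.
\end{equation}

Finally, consider a general admissible modulus $q$. If $q$ has at most two prime factors, then $q\lesssim 1$ and (\ref{5.6}) is trivial. Otherwise write $q=q'q''$, where the number of prime factors of $q'$ is a positive multiple of $3$, and $q''$ has at most two. We have $1/q=a'/q'+a''/q''$ with $(a',q')=1$. The function $e_{q''}(a''c(x))$ is a linear combination of $(q'')^n\lesssim 1$ linear phases, with coefficients of modulus at most $1$, and each phase can be absorbed into $\varphi$. Thus (\ref{5.6}) follows from the case already treated, applied to $a'c$ and $q'$. The theorem follows on taking $\eta$ small in terms of $n$ and $\eps$.
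\end{proof}

\section{Rational repulsion}
We return to the system $\bfC$. Put $\nu=n-\sigma$, and suppose that $\nu\ge 1$. For $a\in \dbZ^R$, the notation $(a,q)=1$ means that $a_1,\ldots ,a_R,q$ have no common factor. The singularities of $a\cdot \bfC$ can be removed by passing to a linear section of bounded height, a device used for example in \cite{BHB}.

\begin{lemma}\label{l61}
Let $q$ be admissible, and suppose that $(a,q)=1$. Then for every real polynomial $\varphi$ of degree at most $2$, and every box $\calB\subseteq [-P,P]^n$, one has
$$\sum_{x\in \calB}e\bigl(a\cdot \bfC(x)/q+\varphi(x)\bigr)\lesssim P^n\left(q^{-1/3}+(q/P^3)^{3/19}\right)^\nu.$$
\end{lemma}

\begin{proof}
For an $n\times \nu$ matrix $T$, let $D(\beta,T)$ be the resultant of the $\nu$ partial derivatives of the form $y\mapsto \beta\cdot \bfC(Ty)$. This is a polynomial with integral coefficients, homogeneous in $\beta$. Over any field, it vanishes precisely when these derivatives have a non-trivial common zero in the algebraic closure. Let $d_0$ be its degree in $T$.

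When $\beta\in \dbC^R\setminus\{0\}$, a general projective subspace of dimension $\nu-1$ misses the singular locus of the hypersurface $\beta\cdot \bfC=0$. By Bertini's theorem, it also meets the rest of that hypersurface transversally. Hence $D(\beta,T)$ does not vanish identically in $T$. The coefficients of $D$ as a polynomial in $T$ are therefore forms in $\beta$ with no non-trivial common complex zero. By the Nullstellensatz, they have none over $\dbF_p$ once $p$ is large in terms of $\bfC$.

It follows that $D(a,T)$ is a non-zero polynomial in $T$ modulo each prime $p\mid q$. Put $B=\lceil 4d_0/\eta\rceil$, so that $B<w$. Among the matrices with entries in $\{1,\ldots ,B\}$, a proportion at most $d_0/B$ satisfy $p\mid D(a,T)$ for a given such prime. Since $q$ has at most $3/\eta$ prime factors, we may choose one of these matrices so that $c(y)=a\cdot \bfC(Ty)$ is non-singular modulo all of them.

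Let $g(x)$ be the summand in the lemma. Then
$$\sum_{x\in \calB}g(x)=(2\lfloor P\rfloor+1)^{-\nu}\sum_{|x|\ll P}\,\sum_{y\in [-P,P]^\nu}1_\calB(x+Ty)g(x+Ty).$$
We remove the factor $1_\calB$ by Fourier inversion, as in \S5, at the cost of a linear phase and a factor $O((\log P)^n)$. For each $x$, the phase in the inner sum is then $c(y)/q$ plus a real polynomial in $y$ of degree at most $2$. The lemma now follows from (\ref{5.6}), applied in $\nu$ variables.
\end{proof}

Recall the definition (\ref{1.1}), and write
$$\calE(V)=\{\alpha\in \dbT^R:|S(\alpha)|\ge VP^n\}\quad \text{and}\quad s_0=\frac{56R}{3\nu}.$$

\begin{lemma}\label{l62}
For each $\eps>0$ one has, uniformly for $V>0$,
$$\operatorname{meas}\calE(V)\ll P^{\eps-3R}V^{-s_0}.$$
\end{lemma}

\begin{proof}
Since $S(\alpha)\ll P^n$, we may suppose that $V\le 1$. Let $q$ be admissible and $(a,q)=1$. Following \cite{RM18}, we write
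$$S(\alpha+a/q)\overline{S(\alpha)}=\sum_{|z|\ll P}\,\sum_{x\in P\grB\cap(P\grB-z)}e\bigl(a\cdot \bfC(x)/q+\alpha\cdot (\bfC(x)-\bfC(x+z))\bigr).$$
The term involving $\alpha$ has degree at most $2$ in $x$. By Lemma \ref{l61}, there is thus a positive number $A$, independent of $\eta$, such that for large $P$ one has
$$|S(\alpha+a/q)S(\alpha)|\le w^AP^{2n}\max\left\{q^{-\nu/3},(q/P^3)^{3\nu/19}\right\}.$$
Put
$$Q_0=(w^AV^{-2})^{3/\nu}\quad \text{and}\quad Q_1=P^3(w^AV^{-2})^{-19/(3\nu)}.$$
We have shown that if $\alpha$ and $\alpha+a/q$ both lie in $\calE(V)$, then
\begin{equation}\label{6.1}
q\le Q_0\quad \text{or}\quad q\ge Q_1.
\end{equation}

We claim that $\operatorname{meas}\calE(V)\lesssim (Q_0/Q_1)^R$. This is trivial when $Q_1\le 1$. Otherwise, since $Q_1\le P^3$, we may multiply together primes from $(w,2w]$ to obtain an admissible number $q_*$ with $Q_1/(2w)\le q_*<Q_1$. Consider a coset of the subgroup $q_*^{-1}\dbZ^R/\dbZ^R$ of $\dbT^R$ which contains a point $\alpha\in \calE(V)$. Every element of this coset has the form $\alpha+a/q$, with $q\mid q_*$ and $(a,q)=1$. By (\ref{6.1}), the number of these elements lying in $\calE(V)$ is at most
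$$\sum_{\substack{q\mid q_*\\ q\le Q_0}}q^R\ll Q_0^R.$$
Each coset has $q_*^R$ elements, and so the claim follows on averaging over the cosets. Since
$$Q_0/Q_1=P^{-3}(w^AV^{-2})^{28/(3\nu)},$$
the lemma follows on taking $\eta$ sufficiently small.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t3}]
One has
$$\int_{\dbT^R}|S(\alpha)|^s\d\alpha=sP^{sn}\int_0^{3^n}V^{s-1}\operatorname{meas}\calE(V)\d V.$$
The range $V\le P^{-3R/s}$ contributes $O(P^{sn-3R})$. Since $s\ge s_0$, Lemma \ref{l62} shows that the remaining range contributes $O(P^{sn-3R+\eps}\log P)$. This suffices, because $\eps$ is arbitrary.
\end{proof}

\section{The asymptotic formula}
We suppose now that $n-\sigma>56R/3$, so that $s_0<1$. For $1\le Y\le P^{1/2}$, let $\grM(Y)$ be the union in $\dbT^R$ of the sets
$$\{a/q+P^{-3}\gamma:|\gamma|\le Y\},$$
with $q\le Y$, $a\in (\dbZ/q\dbZ)^R$ and $(a,q)=1$. These sets are disjoint when $P$ is large.

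\begin{lemma}\label{l71}
For each fixed $\theta\in (0,\frac12]$, there is a number $\delta>0$ such that
$$\int_{\dbT^R\setminus\grM(P^\theta)}|S(\alpha)|\d\alpha\ll P^{n-3R-\delta}.$$
\end{lemma}

\begin{proof}
Let $V^*\subseteq \dbC^n$ be the locus on which the Jacobian matrix of $\bfC$ has rank smaller than $R$. It is the union of the sets $\nabla(\beta\cdot\bfC)=0$, as $\beta$ runs over a projective space of dimension $R-1$. Hence $\dim V^*\le \sigma+R-1<n$. Birch's estimate \cite[Lemma 4.3]{Bir} shows that whenever $\dim V^*<n$, there is a number $\delta_0>0$, depending on $\theta$, such that $|S(\alpha)|\le P^{n-\delta_0}$ for large $P$ and all $\alpha\notin \grM(P^\theta)$. By Lemma \ref{l62}, the integral in question is therefore at most
$$P^n\int_0^{P^{-\delta_0}}\operatorname{meas}\calE(V)\d V\ll P^{n-3R+\eps-\delta_0(1-s_0)}.$$
The lemma follows on choosing $\eps$ small.
\end{proof}

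As in \cite{RM18}, the bound for large values also controls the singular series and the singular integral. Define
$$S_{q,a}=q^{-n}\sum_{x\bmod q}e_q(a\cdot \bfC(x))\quad \text{and}\quad I(\gamma)=\int_\grB e(\gamma\cdot \bfC(u))\d u.$$

\begin{proof}[The proof of Theorem \ref{t2}]
Put $\theta=1/(2R+4)$ and $Y=P^\theta$. Dividing the sum (\ref{1.1}) into residue classes modulo $q$, and comparing each with an integral, we find that on $\grM(Y)$ one has
\begin{equation}\label{7.1}
S(a/q+P^{-3}\gamma)=P^nS_{q,a}I(\gamma)+O(Y^2P^{n-1}).
\end{equation}
The measure of $\grM(Y)$ is $O(Y^{2R+1}P^{-3R})$. The integral over $\grM(Y)$ of the error term in (\ref{7.1}) is therefore $O(P^{n-3R-\theta})$.

Write
$$A(Y)=\sum_{q\le Y}\sum_{\substack{a\bmod q\\ (a,q)=1}}|S_{q,a}|\quad \text{and}\quad B(Y)=\int_{|\gamma|\le Y}|I(\gamma)|\d\gamma.$$
We integrate $|S(\alpha)|$ over $\grM(Y)\setminus\grM(Y^{1/2})$, and compare (\ref{7.1}) with the bound given by Lemma \ref{l71}, applied with $\theta/2$ in place of $\theta$. Thus, for some $\delta_1>0$, we obtain
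\begin{equation}\label{7.2}
A(Y)B(Y)-A(Y^{1/2})B(Y^{1/2})\ll Y^{-\delta_1}.
\end{equation}
Since $P$ is arbitrary, this holds for all large $Y$. The functions $A$ and $B$ are non-decreasing, with $A(1)=1$ and $B(1)>0$. Hence (\ref{7.2}) implies that both $A(Y)-A(Y^{1/2})$ and $B(Y)-B(Y^{1/2})$ are $O(Y^{-\delta_1})$. On summing these bounds with $Y^2,Y^4,\ldots$ in place of $Y$, we see that
\begin{equation}\label{7.3}
\grS(m)=\sum_{q=1}^\infty\sum_{\substack{a\bmod q\\ (a,q)=1}}S_{q,a}e_q(-a\cdot m)\quad \text{and}\quad \grJ(\mu)=\int_{\dbR^R}I(\gamma)e(-\gamma\cdot\mu)\d\gamma
\end{equation}
converge absolutely. Moreover, the tails $q>Y$ and $|\gamma|>Y$ contribute $O(Y^{-\delta_1})$, uniformly in $m$ and $\mu$.

By orthogonality,
$$N(P;m)=\int_{\dbT^R}S(\alpha)e(-\alpha\cdot m)\d\alpha.$$
We apply Lemma \ref{l71} outside $\grM(Y)$ and (\ref{7.1}) on $\grM(Y)$, and then complete the series and the integral. This gives the asymptotic formula of the theorem.
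\end{proof}

\begin{proof}[The proof of Theorem \ref{t1}]
We first recall why $\sigma\le R-1$ for a non-singular system. Let $\beta\ne 0$, and suppose without loss that $\beta_R\ne 0$. If the cone $\nabla(\beta\cdot\bfC)=0$ had dimension at least $R$, then it would contain a point $x\ne 0$ with $C_1(x)=\ldots =C_{R-1}(x)=0$. Euler's identity would give $\beta\cdot \bfC(x)=0$, and hence $C_R(x)=0$. Then $x$ would be a singular zero of $\bfC$, contrary to hypothesis. Consequently,
$$n-\sigma\ge \lfloor 59R/3\rfloor-R+1>56R/3,$$
and Theorem \ref{t2} gives the required formula, with $\grS=\grS(0)$ and $\grJ=\grJ(0)$.

The positivity of these constants follows in the usual way. The absolutely convergent series $\grS$ is the product of its Euler factors, and these are the $p$-adic densities. Each is positive, by Hensel's lemma, when there is a non-singular $p$-adic zero. Since $I$ is integrable, the function $\grJ(\mu)$ is the continuous density of the image under $\bfC$ of Lebesgue measure on $\grB$. By the implicit function theorem, it is positive at $\mu=0$ when the interior of $\grB$ contains a non-singular real zero. Under our hypothesis, every non-trivial zero over $\dbR$ or $\dbQ_p$ is non-singular. Finally, if $\bfC$ has non-trivial zeros in every completion of $\dbQ$, we may take $\grB$ to be a small box about a suitably scaled real zero. Then $N(P;0)\to\infty$, and the Hasse principle follows.
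\end{proof}

\end{document}
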